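\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\nn}{\mathrm n}

\title{An attracting heteroclinic cycle with chaotic switching in the Kuramoto--Sivashinsky PDE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the periodic Kuramoto--Sivashinsky equation has an asymptotically stable heteroclinic cycle for an open interval of parameters. This confirms a prediction made in 1989--90 by Armbruster, Guckenheimer and Holmes and by Kevrekidis, Nicolaenko and Scovel. Generic solutions in its basin have no time average. The cycle branches at each fixed point, and every infinite sequence of branches is followed by some solution. For a residual set of parameters in the interval, this switching occurs in every open subset of the basin. The equation then depends sensitively on initial conditions throughout an open set. The proofs use no computer assistance.
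\end{abstract}

\section*{Introduction}

We describe an attractor of the Kuramoto--Sivashinsky equation (the KS equation) which is made of heteroclinic connections, together with the behavior of the solutions it attracts. The equation is
\begin{equation}\label{ks}
u_t=-\mu u_{xxxx}-u_{xx}+(u^2)_x,\qquad u(t,x+2\pi)=u(t,x),\qquad \int_0^{2\pi}u\,dx=0 .
\end{equation}
No parity is imposed on $u$. Writing $u=\sum_{k\ge1}(iz_ke^{ikx}+\text{c.c.})$, we obtain
\begin{equation}\label{ladder}
\dot z_k=F_k(z):=\lambda_kz_k+kB_k(z),\qquad \lambda_k=k^2(1-\mu k^2),\qquad
B_k(z)=2\sum_{j\ge1}\bar z_jz_{j+k}-\sum_{j=1}^{k-1}z_jz_{k-j}.
\end{equation}
This system commutes with the translations $\tau_\theta:z_k\mapsto e^{ik\theta}z_k$ and the reflection $\kappa:z\mapsto\bar z$. Real sequences correspond to odd functions $u$.

Most rigorous work on the dynamics of \eqref{ks} concerns odd functions and is computer assisted, beginning with \cite{ZM}. Kubica, Zgliczy\'nski and Kalita \cite{KZK} described the dynamics near the pitchfork bifurcations at $\mu=1$ and $\mu=1/4$, and proved connections from the origin for $\mu=0.99$ and $\mu=0.75$. Wilczak and Zgliczy\'nski proved symbolic dynamics on a compact invariant set for $\mu=0.1212$ \cite{WZ1}, and an attracting periodic orbit for $\mu=0.127$ \cite{WZ2}. In the results known to us, whenever the behavior of an open set of solutions is determined, these solutions tend to a fixed point or a periodic orbit.

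A different behavior has long been expected of the $\pi$-periodic fixed point born at $\mu=1/4$. In the simulations of \cite{KNS}, for roughly $17<4/\mu<22.5$, solutions rest near this point, leave it in a burst, and return to a copy shifted by $\pi/2$. Such cycles were established in the normal form of the $1{:}2$ mode interaction \cite{AGH1,PJ}, and were found in a truncated reduction of the KS equation \cite{AGH2}. These results do not give a proof for \eqref{ks}, where the first two modes are never critical together. Our first result is such a proof.

\begin{mainthm}\label{A}
There is an open interval $J$ containing $0.215$ such that the following holds for $\mu\in J$.
\begin{itemize}
\item[(i)] There are a $\pi$-periodic fixed point $e^+\ne0$ and an odd solution $\gamma$ connecting $e^+$ to $e^-=\tau_{\pi/2}e^+$. Hence the orbits $\gamma_j=\tau_{j\pi/2}\gamma$, $j\in\mathbb Z/4$, together with $e^\pm$, form a heteroclinic cycle $\Gamma$.
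\item[(ii)] The set $\Sigma=\bigcup_\theta\tau_\theta\Gamma$ is asymptotically stable in $L^2$. Every solution in its basin $\B$ approaches a single translate of $\Gamma$.
\item[(iii)] For all initial data in the open set $\B$, outside a countable union of $C^1$ hypersurfaces, the average $\frac1t\int_0^tu(s)\,ds$ has no limit as $t\to\infty$.
\end{itemize}
\end{mainthm}

After $\gamma_j$ a solution may continue along $\gamma_{j+1}$ or $\gamma_{j-1}$. Its choices form a sequence of signs (Definition \ref{follow}). The next two results say that these choices are unrestricted.

\begin{mainthm}\label{B}
Let $\mu\in J$ and $\varepsilon>0$. Every sequence of signs is $\varepsilon$-followed on $[0,\infty)$ by some solution.
\end{mainthm}

\begin{mainthm}\label{C}
For a residual set of $\mu\in J$ the following holds. Given $\varepsilon>0$ and a nonempty open set $U\subset\B$, there is $t_0$ such that every sequence of signs is $\varepsilon$-followed on $[t_0,\infty)$ by a solution starting in $U$. The equation depends sensitively on initial conditions at every point of $\B$. For a residual set of initial data in $\B$, the sequence of signs contains every finite word.
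\end{mainthm}

The map $u\mapsto nu(n^2t,nx)$ replaces $\mu$ by $\mu/n^2$, and the intervals $J/n^2$ cover all small $\mu>0$. So a rescaled cycle with arbitrary switching exists for every sufficiently small $\mu$, although we do not claim that it attracts there.

To our knowledge, Theorem \ref{C} is the first proof of chaotic behavior of the KS equation on an open set of initial data. This chaos slows down: the times between bursts grow at least geometrically, and $\Sigma$ is not a strange attractor. We also do not quantify the length of $J$.

Let us indicate where the ideas come from. The trapping set is found by the background function method of \cite{NST}. Cone conditions are used as in \cite{KZK}, but with the weights $1/k$. With these weights most of the coupling between modes cancels, which makes the global estimates short enough to do by hand. Stability comes from the usual comparison of contracting and expanding eigenvalues \cite{KM}, and divergent averages from Bowen's mechanism \cite{Ta}. Switching near an attracting network with complex eigenvalues was shown for finite-dimensional examples in \cite{HK,Ro}. It requires two nondegeneracy conditions along the whole connection, which we verify for the PDE.

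Sections \ref{s1} and \ref{s2} contain definitions and basic identities. We construct the connection in Section \ref{s3} and study the linearization along it in Section \ref{s4}. Section \ref{s5} treats the return map, and Section \ref{s6} contains the proofs of the theorems. Appendix \ref{app} shows that a ratio of eigenvalues varies with $\mu$, which is needed for Theorem \ref{C}.

\section{The semiflow, the cycle and switching}\label{s1}

Let $X=\ell^2(\mathbb C)$, regarded as a real Hilbert space with norm $|z|$. Put $|z|_m^2=\sum_{k\ge m}|z_k|^2$, and let $X_{-2}$ have the norm $|(k^{-2}z_k)|$. Since $|B_k(z)|\le3|z|^2$, the nonlinearity is a bounded quadratic map $X\to X_{-2}$. Thus \eqref{ladder} is a semilinear parabolic equation in the sense of \cite{He}. By the identity
\begin{equation}\label{energy}
\re\sum_kk\bar z_kB_k(z)=0
\end{equation}
it defines a global semiflow $\varphi_t$.

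We use three standard facts \cite[Chapters 3 and 7]{He}, \cite[Section III.6]{Te}.
\begin{itemize}
\item For $t>0$ the map $\varphi_t$ is smooth from $X$ into every Sobolev space, and it depends continuously on $\mu$. This justifies our manipulations with series.
\item The derivative $D\varphi_t(z)$ has dense range, by backward uniqueness for the adjoint equation.
\item (Persistence of dichotomies.) Suppose that the coefficients of a linearized equation converge as $t\to\infty$. Suppose that the limit operator has no eigenvalue on the line $\re\omega=-\eta$, and has $n$ eigenvalues to the right of it. Then for large $t_0$, the data at time $t_0$ of the solutions which are $o(e^{-\eta t})$ form a subspace of codimension $n$.
\end{itemize}

At a real fixed point with only even modes, the linearization preserves four \emph{sectors}. They consist of the real or imaginary sequences supported on the even or odd modes. We write $(\partial z)_k=ikz_k$ for the generator of translations.

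\begin{definition}\label{follow}
Let $s\in\{\pm1\}^{\mathbb N}$, and put $j_0=0$, $j_n=j_{n-1}+s_n$. A solution $z$ \emph{$\varepsilon$-follows} $s$ on $[t_0,\infty)$ if there are an angle $\theta$, a partition of $[t_0,\infty)$ into consecutive intervals $I_0,I_1,\dots$, and times $t_n\in I_n$ such that
\[
|z(t)-\tau_\theta\gamma_{j_n}(t-t_n)|<\varepsilon\quad\text{for }t\in I_n,\ n\ge0 .
\]
\end{definition}

\section{Cone conditions in the Fourier basis}\label{s2}

Let $a(t)$ be a real solution. Its real perturbations $b$ (for $\epsilon=+1$) and imaginary perturbations $ib$ (for $\epsilon=-1$) satisfy
\begin{equation}\label{lin}
\frac{\dot b_k}k=\frac{\lambda_k}kb_k+2\sum_j\big(\sgn(j-k)\,a_{|j-k|}+\epsilon a_{j+k}\big)b_j .
\end{equation}
The part $v$ of $a$ supported on the odd modes also solves \eqref{lin}, with $\epsilon=+1$ and with $a$ replaced by its even modes. Define
\[
\Q_m(b)=\sum_{k\le m}\frac{b_k^2}k-\sum_{k>m}\frac{b_k^2}k .
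\]
The first term in the sum in \eqref{lin} is antisymmetric in $j,k$. Hence $\frac12\frac d{dt}\Q_m(b)$ equals
\begin{equation}\label{Dm}
\D_m^\epsilon(a,b)=\sum_{k\le m}\frac{\lambda_k}kb_k^2-\sum_{k>m}\frac{\lambda_k}kb_k^2
+4\sum_{k\le m<j}a_{j-k}b_kb_j+2\epsilon\Big(\sum_{j,k\le m}-\sum_{j,k>m}\Big)a_{j+k}b_jb_k .
\end{equation}
If $b$ has only odd modes, then only the even modes of $a$ appear here.

\begin{lemma}\label{hankel}
If $0<g_m\le g_{m+1}\le\dots$, then
\[
\Big|\sum_{j,k\ge m}a_{j+k}b_jb_k\Big|\le|a|_{2m}\Big(\frac1{g_m}\sum_{k\ge m}\frac1{g_k}\Big)^{1/2}\sum_{k\ge m}g_kb_k^2 .
\]
\end{lemma}
\begin{proof}
The left side is at most $|a|_{2m}|b|_m\sum_{j\ge m}|b_j|$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{inertia}
Let $a$ be a real fixed point with only even modes, and fix a sector. Assume that for the modes of this sector $\lambda_k+\eta$ is positive if $k\le m$ and negative if $k>m$. Assume also that $\D_m^\epsilon(a,b)+\eta\Q_m(b)>0$ for all $b\ne0$ in the sector. Then no eigenvalue in the sector has real part $-\eta$. The number of eigenvalues with larger real part equals the number of modes $k\le m$ in the sector.
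\end{lemma}
\begin{proof}
The inequality is affine in $a$ and holds for $a=0$. So it holds for $sa$, $0\le s\le1$. It says that $e^{2\eta t}\Q_m(b(t))$ strictly increases along nonzero solutions, which excludes eigenvalues with real part $-\eta$. The operators are uniformly sectorial with compact resolvent. Hence the number of eigenvalues to the right of this line is the same for $s=1$ as for $s=0$.
\end{proof}

\section{Analytical proof of the heteroclinic connection}\label{s3}

In this section and the next we compute with $\mu=\mu_0=0.215$. The final inequality in each proof has room to spare, and $\lambda_k(\mu)/\lambda_k(\mu_0)\to1$ uniformly in $k$ as $\mu\to\mu_0$. The conclusions therefore hold on an open interval $J\ni\mu_0$, which we shrink later as needed.

We have $\lambda_1=0.785$ and $\lambda_2=0.56$. For $k\ge3$ put $d_k=|\lambda_k|/k$, so that
\[
d_3=2.805,\quad d_4=9.76,\quad d_5=21.875,\quad d_6=40.44,\quad d_7=66.745,\quad d_8=102.08 .
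\]
Since $d_k\ge0.199k^3$ for $k\ge8$,
\begin{equation}\label{sums}
\sum_{k\ge3}d_k^{-1}<0.59,\qquad\sum_{k\ge6}d_k^{-2}<0.033^2,\qquad\sum_{k\ge8}d_k^{-2}<0.015^2 .
\end{equation}
For real $a$ we write $B_k=2C_k-A_k$, where $C_k=\sum_ja_ja_{j+k}$ and $A_k=\sum_{j<k}a_ja_{k-j}$.

\subsection{The trapping set and the fixed points}

Let $V(a)=|a-\phi|^2$, where $\phi_2=-0.56$, $\phi_4=-0.28$ and all other $\phi_k$ vanish. Let $K$ be the set of real sequences such that
\[
V\le3.24,\quad-0.75\le a_4\le0.51,\quad|a_5|\le0.31,\quad|a_6|\le0.135,\quad|a|_6\le0.156,\quad|a|_8\le0.043 .
\]
The first condition alone gives $-2.36\le a_2\le1.24$, $|a|\le2.43$, $|a|^2\le5.9$ and $|a_1a_3|\le1.62$.

\begin{lemma}[\textbf{Step I -- the trapping set}]\label{trap}
Every real solution is bounded for $t\ge0$. A real solution which is bounded for all $t\in\mathbb R$ stays in $K$.
\end{lemma}
\begin{proof}
By \eqref{energy}, $\frac12\dot V=\sum\lambda_ka_k^2+0.56\dot a_2+0.28\dot a_4$. The terms with $a_1a_3$ cancel, and
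\[
\tfrac12\dot V=-0.335a_1^2-8.415a_3^2-0.56a_2^2+0.3136a_2+2.24a_2a_4-39.04a_4^2-10.9312a_4+R,
\]
where
\[
R=\sum_{k\ge5}\lambda_ka_k^2+2.24\Big[(a_1+a_3)a_5+(a_2+a_4)a_6+a_3a_7+a_4a_8+\sum_{j\ge5}a_j(a_{j+2}+a_{j+4})\Big].
\]
The last sum is at most $2|a|_5^2$. Completing squares in $a_5,\dots,a_8$ gives
\begin{align*}
R+\tfrac12|a|_5^2&\le1.12^2\Big[\frac{(a_1+a_3)^2}{104}+\frac{(a_2+a_4)^2}{237}+\frac{a_3^2}{462}+\frac{a_4^2}{811}\Big]\\
&\le0.013a_1^2+0.7a_3^2+0.006a_2^2+0.06a_4^2 .
\end{align*}
Hence
\begin{align*}
\tfrac12\dot V+0.32V&\le-0.234a_2^2+0.672a_2+0.12544+(2.24a_2-10.752)a_4-38.66a_4^2\\
&\le0.8731+0.3606|a_2|-0.2015a_2^2<1.035 .
\end{align*}
This proves the first claim. It also gives $V<3.24$ along solutions bounded on $\mathbb R$.

For such a solution put $M_k=\sup_t|a_k|$ and $S_m^2=\sum_{k\ge m}M_k^2$. For $k\ge3$, variation of constants shows that $d_ka_k$ lies between the infimum and the supremum of $B_k$. In particular $S_m<\infty$. We have $2|C_k|\le4.86S_{k+1}$ and $|A_k|\le5.9$. By \eqref{sums}, $S_6\le0.033(5.9+4.86S_6)$. We get in turn
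\[
S_6\le0.24,\quad M_5\le0.33,\quad S_5\le0.41,\quad M_4\le0.81,\quad S_4\le0.91 .
\]
These bounds improve the estimates of $A_k$:
\begin{gather*}
|A_k|\le M_4^2+4.86S_5\le2.65\quad(k\ge8),\qquad|A_7|\le4.86S_4\le4.43,\\
|A_6|\le a_3^2+1.62|a_2|+0.66|a_1|\le V+1.68\le4.92 .
\end{gather*}
Repeating the argument from $k=8$ downwards gives
\[
S_8\le0.043,\quad M_7\le0.07,\quad S_7\le0.083,\quad M_6\le0.132,\quad S_6\le0.156,\quad M_5\le0.305,\quad S_5\le0.343 .
\]
Finally $-3.24\le A_4\le2.36^2$ and $2|C_4|\le1.67$, which gives the bounds on $a_4$.
\end{proof}

\begin{lemma}[\textbf{Step II -- the fixed points}]\label{fixed}
There is a real fixed point $e^+$ with only even modes, $e^+_{2j}=w_j$, such that
\[
w_1\in[1.172,1.174],\quad w_2\in[-0.1391,-0.139],\quad w_3\in[0.008,0.0082],\quad|w_j|\le6\cdot10^{-j}\ \ (j\ge4).
\]
\end{lemma}
\begin{proof}
These conditions define a compact convex set. On it consider the continuous map
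\begin{gather*}
w_1'=\Big(-d_4w_2+2\sum_iw_iw_{i+2}\Big)^{1/2},\qquad w_2'=-\frac{\lambda_2}4-\frac1{w_1}\sum_{i\ge2}w_iw_{i+1},\\
w_j'=\frac1{d_{2j}}\Big(2\sum_iw_iw_{i+j}-\sum_{i<j}w_iw_{j-i}\Big)\quad(j\ge3).
\end{gather*}
Its fixed points are fixed points of \eqref{ladder}. Substituting the bounds gives
\[
w_1'\in[1.1726,1.1735],\qquad w_2'\in[-0.13906,-0.13902],\qquad w_3'\in[0.00802,0.00812].
\]
Since $|w_i|\le14\cdot10^{-i}$ for all $i$, for $j\ge4$ we have $10^j|w_j'|\le(196(j-1)+4)/d_{2j}\le5.8$. Schauder's theorem applies.
\end{proof}

The point $e^-=\tau_{\pi/2}e^+$ has the modes $e^-_{2j}=(-1)^jw_j$. Both $e^+$ and $e^-$ lie in the interior of $K$.

\subsection{Proof of the connection}

We show that a solution leaving $e^+$ must reach negative values of $a_2$, that it cannot come back, and that it then converges to $e^-$. By Lemma \ref{hankel} and \eqref{sums}, for $a\in K$,
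\begin{equation}\label{H3}
\Big|\sum_{j,k\ge3}a_{j+k}b_jb_k\Big|\le0.072\sum_{k\ge3}d_kb_k^2 .
\end{equation}

\begin{lemma}[\textbf{Step IIIa -- leaving the source}]\label{leave}
There is $c>0$ such that $\D_1^+(a,b)\ge c|b|^2$ whenever $a\in K$, $a_2\ge-0.26$, and $b$ has only odd modes.
\end{lemma}
\begin{proof}
By \eqref{Dm} and \eqref{H3},
\[
\D_1^+\ge(0.785+2a_2)b_1^2+4b_1\sum_{j\ge3}a_{j-1}b_j+0.856\sum_{k\ge3}d_kb_k^2 .
\]
Complete the squares in $b_5,b_7,\dots$ using $0.85d_kb_k^2$. This costs at most $0.123b_1^2$, so
\[
\D_1^+\ge(0.662+2a_2)b_1^2+4a_2b_1b_3+2.38b_3^2+0.005\sum_{k\ge5}d_kb_k^2 .
\]
The right side is positive definite, because $0.662+2a_2>1.69a_2^2$ on $[-0.26,1.24]$.
\end{proof}

Put $Y=\sum_{k\ge3}a_k^2/k$ and $\Psi=a_2+Y$.

\begin{lemma}[\textbf{Step IIIb -- the connecting region}]\label{barrier}
Let $a\in K$.
\begin{itemize}
\item[(i)] If $a_2\ge-0.26$ and $Y\ge0.19$, then $\dot Y<0$.
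\item[(ii)] If $-0.15\le\Psi<0$, then $\dot\Psi\le0.45\Psi$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $D=\sum_{k\ge3}d_ka_k^2$, so $D\ge8.415Y$. In $\sum_{k\ge3}a_kB_k$ the product $a_ia_ja_{i+j}$ has the coefficient $1_{i\ge3}+1_{j\ge3}-1_{i+j\ge3}$. Hence, by \eqref{H3},
\begin{equation}\label{Y}
\tfrac12\dot Y=-D-2a_1a_2a_3-a_2^2a_4+\sum_{i,j\ge3}a_ia_ja_{i+j}\le-0.928D+2|a_1a_2a_3|+a_2^2|a_4| .
\end{equation}

(i) Suppose that $\dot Y\ge0$. Use the Cauchy--Schwarz inequality and $a_1^2\le3.24-(a_2+0.56)^2$. For $-0.26\le a_2\le1.24$ we get
\[
0.928^2D\le\frac{4a_1^2a_2^2}{d_3}+\frac{a_2^4}{d_4}\le a_2^2\,(4.174-1.597a_2-1.323a_2^2)\le1.36 .
\]
So $Y<0.188$.

(ii) Put $c=-\Psi$, so that $|a_2|=c+Y$. We have $3Y\le V+3\cdot0.28^2$. Hence $Y\le1.16$ and $|a_2|\le1.31$. By \eqref{Y},
\[
\dot\Psi\le-0.56|a_2|-2a_1^2+4(1+|a_2|)|a_1a_3|+6.62|a_2a_4|+4\sum_{j\ge3}|a_ja_{j+2}|-1.856D .
\]
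We estimate the terms as follows:
\begin{gather*}
4(1+|a_2|)|a_1a_3|\le4.6|a_1a_3|+6.48Y,\qquad6.62|a_2a_4|\le16a_4^2+0.685a_2^2,\\
0.685a_2^2-0.56|a_2|\le-0.457|a_2|+0.9Y\le-0.45c+0.45Y,\\
4\sum_{j\ge3}|a_ja_{j+2}|\le0.125(a_3^2+a_4^2)+36|a|_5^2 .
\end{gather*}
The multiples of $Y$ add up to less than $7Y$. All terms with $a_k^2$, $k\ge4$, are absorbed by $-1.856D$. There remains
\[
\dot\Psi\le-0.45c-2a_1^2+4.6|a_1a_3|-2.74a_3^2\le-0.45c .\qedhere
\]
\end{proof}

\begin{lemma}[\textbf{Step IIIc -- the basin of the target}]\label{target}
Let $b=a-e^-$ and $W=\frac12|b|^2-0.12\,b_2b_4$. There is $c>0$ such that $\dot W\le-c|b|^2$ whenever $a\in K$ and $a_2\le-0.15$.
\end{lemma}
\begin{proof}
Put $m=-a_2\in[0.15,2.36]$. Let $r$ be the norm of $(b_6,b_8,\dots)$ and $r'$ the norm of $(b_5,b_7,\dots)$. We have $|b_2|\le1.19$, $|b_4|\le0.65$ and $0<0.56+4w_2\le0.004$.

Expanding \eqref{energy} at $e^-+b$ gives $\frac12\frac d{dt}|b|^2=\sum\lambda_kb_k^2-\sum ke^-_kB_k(b)$. That is,
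\[
\tfrac12\tfrac d{dt}|b|^2=\sum\lambda_kb_k^2+w_1\big(4C_2(b)-2b_1^2\big)-w_2\big(8C_4(b)-4b_2^2-8b_1b_3\big)+R .
\]
Since $\sum_{k\ge6}k|e^-_k|\le0.055$, we have $|R|\le0.11|b_2|(|b_4|+2r)+0.17(|b|^2-b_2^2)$. Moreover
\begin{align*}
\dot b_2&=(0.56+4w_2)b_2-4mb_4-2b_1^2+4\sum_{j\text{ odd}}b_jb_{j+2}+R_2,\\
\dot b_4&=-39.04b_4+4(w_1+m)b_2-8b_1b_3+8\sum_{j\text{ odd}}b_jb_{j+4}+R_4,
\end{align*}
where
\begin{align*}
R_2&=4\sum_{j\ge4\text{ even}}(a_jb_{j+2}+e^-_{j+2}b_j),&|R_2|&\le0.04|b_4|+3.2r,\\
R_4&=8\sum_{j\text{ even}}(a_jb_{j+4}+e^-_{j+4}b_j),&|R_4|&\le0.067|b_2|+0.01|b_4|+19.5r .
\end{align*}
Collect the terms, using the bounds on $|b_2|$ and $|b_4|$ where they multiply two odd modes. We obtain
\begin{align*}
\dot W\le{}&-(0.55+0.48m)b_2^2+9.5|b_2b_4|-(38.8-0.48m)b_4^2+(3.7|b_2|+6.3|b_4|)r-236r^2\\
&-1.2b_1^2+5.1|b_1b_3|-8.2b_3^2+(2.3|b_1|+7.3|b_3|)r'-101r'^2 .
\end{align*}
Completing the squares in $r$ and $r'$ leaves $-r^2-r'^2$ and the two forms
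\[
-(0.535+0.48m)b_2^2+9.56|b_2b_4|-(38.7-0.48m)b_4^2,\qquad-1.18b_1^2+5.2|b_1b_3|-8b_3^2 .
\]
Both are negative definite. For the first, $4(0.535+0.48m)(38.7-0.48m)\ge93>9.56^2$.
\end{proof}

\begin{theorem}\label{conn}
In the space of real sequences, $e^-$ is linearly stable, and $e^+$ is hyperbolic with one unstable eigenvalue $\lambda_u$. Each branch $\gamma$ of the unstable manifold of $e^+$ lies in $K$ and converges to $e^-$.
\end{theorem}
\begin{proof}
Lemma \ref{target} gives a strict quadratic Lyapunov function near $e^-$, so $e^-$ is linearly stable. The translation $\tau_{\pi/2}$ preserves the real even sector, so this sector is stable at $e^+$ too. By Lemmas \ref{leave} and \ref{inertia}, the real odd sector at $e^+$ has one positive eigenvalue, and its other eigenvalues have negative real parts.

By Lemma \ref{trap}, $\gamma$ lies in $K$. Let $v$ be its part supported on the odd modes. Then $v\ne0$ and $v\to0$ as $t\to-\infty$. While $a_2\ge-0.26$, Lemma \ref{leave} shows that $\Q_1(v)$ is positive and grows exponentially. Since $\gamma$ is bounded, there is a first time when $a_2=-0.26$.

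We have $Y(e^+)<0.19$, so at that time $Y\le0.19$ by Lemma \ref{barrier}(i). Hence $\Psi\le-0.07$. By Lemma \ref{barrier}(ii), $a_2\le\Psi\le-0.15$ for all large $t$. Lemma \ref{target} now gives $\gamma(t)\to e^-$.
\end{proof}

\section{Cone conditions along the connection and the eigenvalues}\label{s4}

\begin{lemma}\label{cone}
Let $a\in K$ and $b\ne0$. Then $\D_3^-(a,b)+25\Q_3(b)>0$. If $b$ has only odd modes, then also $\D_3^+(a,b)+25\Q_3(b)>0$.
\end{lemma}
\begin{proof}
The diagonal coefficients are $25.785$, $12.78$, $5.528\ldots$ for $k=1,2,3$, and $h_k=d_k-25/k$ for $k\ge4$. We have $h_4=3.51$ and $\sum h_k^{-1}<0.44$. By Lemma \ref{hankel}, the sum over $j,k>3$ in \eqref{Dm} costs at most $0.031\sum h_kb_k^2$. It leaves the coefficients $h_k'=0.969h_k$, and
\[
h_4'>3.4,\qquad h_5'>16.3,\qquad h_6'>35,\qquad h_7'>61 .
\]

Let $\epsilon=-1$. In the sum over $j,k\le3$ we use $2a_2\le2.48$, $2a_4\le1.02$, $2a_6\le0.27$ and
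\[
4|a_3b_1b_2|\le5b_1^2+0.8a_3^2b_2^2,\qquad4|a_4b_1b_3|\le9b_1^2+0.25b_3^2,\qquad4|a_5b_2b_3|\le1.1b_2^2+0.35b_3^2 .
\]
This leaves at least the coefficients $l_1=9.3$, $l_2=10.66-0.8a_3^2\ge8.06$ and $l_3=4.65$. By the Cauchy--Schwarz inequality it is enough to show that
\[
\Phi:=\sum_{k\le3<j}\frac{4a_{j-k}^2}{l_kh_j'}<1 .
\]
In the term with $(k,j)=(2,4)$ use $1/l_2\le0.0939+0.0094a_3^2$ and $a_2^2\le5.57$. In the other terms use $l_2\ge8.06$. This gives
\begin{align*}
\Phi&\le0.254(a_1^2+a_3^2)+0.164a_2^2+0.06|a|_4^2\\
&\le0.254V+\big[0.164a_2^2-0.254(a_2+0.56)^2\big]+\big[0.06a_4^2-0.254(a_4+0.28)^2\big]\\
&\le0.823+0.146+0.007<1 .
\end{align*}

Now let $\epsilon=+1$, and let $b$ have only odd modes. The same $l_1$ and $l_3$ can be used, since $b_2=0$ and $2|a_2|\le4.72$. Only odd $j,k$ occur in $\Phi$, so $\Phi\le0.06|a|^2<1$.
\end{proof}

\begin{lemma}\label{spec}
At $e^-$ the spectrum has the following form.
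\begin{itemize}
\item[(i)] In the real even sector all eigenvalues have negative real parts.
\item[(ii)] In the imaginary even sector there is the simple eigenvalue $0$, with eigenvector $\partial e^-$. The others have real parts below $-25$.
\item[(iii)] In the imaginary odd sector exactly two eigenvalues have real parts at least $-25$. One is $\lambda_u\in(1,2)$ and the other is negative.
\item[(iv)] In the real odd sector there is a pair $-\alpha\pm i\beta$ with $3<\alpha<7$ and $\beta>0$. The others have real parts below $-25$.
\end{itemize}
\end{lemma}
\begin{proof}
The map $\tau_{\pi/2}$ takes the real odd sector at $e^+$ to the imaginary odd sector at $e^-$. So Theorem \ref{conn} and Lemmas \ref{inertia} and \ref{cone} give everything except the location of $\lambda_u$ and of the two leading eigenvalues in (iv).

Write $e=e^-$. In the variables $b_k/\sqrt k$, $k$ odd, the operator has the matrix
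\[
\lambda_k\delta_{kj}+2\sqrt{jk}\,\big(\sgn(j-k)e_{|j-k|}+\epsilon e_{j+k}\big).
\]
The symmetric part of its block with $j,k\ge5$ is at most $-109.3$. Restricted to the indices $\ge5$, row $1$ and column $1$ have norms at most $0.67$, and row $3$ and column $3$ have norms at most $9.2$.

Eliminate the modes $k\ge5$. An eigenvalue $\omega$ with $\re\omega>-25$ is then an eigenvalue of a $2\times2$ matrix $(m_{kj})=M_0+M_1(\omega)$. Here $M_0$ is the block with $j,k\in\{1,3\}$, the matrix $M_1(\omega)$ is real for real $\omega$, and
\[
\|M_1(\omega)\|\le\frac{0.67^2+9.2^2}{109.3+\re\omega}<1.01 .
\]
The symmetric part of $M_0$ is at least $-8.5$, so in fact $\re\omega\ge-9.51$. Using this in the bound for each entry of $M_1$, we find that the $m_{kj}$ lie in the following discs.
\[
\begin{array}{c|cccc}
&m_{11}&m_{13}&m_{31}&m_{33}\\\hline
\text{center for }\epsilon=+1&-1.561&-4.545&3.582&-8.464\\
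\text{center for }\epsilon=-1&3.131&-3.582&4.545&-8.366\\
\text{radius}&0.01&0.07&0.07&0.85
\end{array}
\]

Let $\epsilon=+1$. Then $2\omega=m_{11}+m_{33}\pm\sqrt\Delta$, where $\Delta=(m_{11}-m_{33})^2+4m_{13}m_{31}$ satisfies $|\Delta+17.47|<15$. So $\re\Delta<0$, and $\omega$ cannot be real. Also $|\re\sqrt\Delta|^2\le\frac12|\im\Delta|\le7.5$, which gives $3.2<-\re\omega<6.9$.

Let $\epsilon=-1$ and $\omega=\lambda_u$. Then $(m_{11}-\omega)(\omega-m_{33})=-m_{13}m_{31}\in[15.7,16.9]$. The left side exceeds $18$ for $0\le\omega\le1$, and it is less than $13$ for $\omega\ge2$.
\end{proof}

\section{The return map}\label{s5}

In this section all objects depend continuously on $\mu\in J$, and all constants are uniform in $\mu$.

\subsection{Passage near the fixed point}

Let $e=e^-$, and let $\N$ be the set of $z$ for which $z_2$ is real and negative. For $z$ near $\N$, let $\nn(z)$ be the translate of $z$ by a small angle that lies in $\N$. A solution with $z_2\ne0$ can be written as $\tau_{\theta(t)}z(t)$ with $z(t)\in\N$, where
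\begin{equation}\label{red}
\dot z=F(z)-c(z)\partial z,\qquad\dot\theta=c(z):=\frac{\im F_2(z)}{2z_2}.
\end{equation}
The equation for $z$ is again semilinear parabolic, with a real analytic nonlinearity. It commutes with $\kappa$ and with $\kappa'=\kappa\tau_\pi$. The function $c$ is odd under both. The orbit $\gamma$ is fixed by $\kappa$, and $\gamma_{\pm1}$ are fixed by $\kappa'$.

The linearization $L$ of \eqref{red} at $e$ has the spectrum of Lemma \ref{spec} with $0$ removed. So $e$ is hyperbolic, and its unstable branches are $\gamma_{\pm1}$. Let $\xi(z)$ be the unstable coordinate of $z-e$, chosen positive on $\gamma_1$, and let $y(z)$ be the stable component. The local stable manifold is the zero set of an analytic function $\sigma=\xi-h(y)$, where $h(y)=O(|y|^2)$. This function is odd under $\kappa$.

Put $\zeta=\frac12(z-\kappa'z)$. It lies in the sum of the real odd and imaginary even sectors. Let $Z$ be the plane belonging to $-\alpha\pm i\beta$, let $P$ be the spectral projection onto $Z$, and let $L_0=L|_Z$.

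We use Shilnikov's boundary value problem \cite{Sh}. Let $\rho$ be small, let $T$ be large, and let $|y|\le2\rho$. There is exactly one solution on $[0,T]$ near $e$ with $y(z(0))=y$ and $\xi(z(T))=\rho$, and likewise with $-\rho$. It is obtained by contraction from the variation of constants formula, as in the proof of the saddle point property \cite[Theorem 5.2.1]{He}. For some $\nu\in(0,1)$ and $C$ independent of $\rho$, it satisfies
\begin{equation}\label{g}
|z(t)-e|\le C\rho\,g(t),\qquad g(t)=e^{-\nu t}+e^{-\nu(T-t)} .
\end{equation}
As $T\to\infty$, $z(T+\cdot)$ converges to an unstable branch, uniformly in $y$.

Every $z$ near $e$ with $\sigma(z)\ne0$ is the initial point of such a solution. Here $T=T(z)$ is the first time when $|\xi|=\rho$, and the sign is that of $\sigma(z)$. At that time $\dot\xi=\lambda_u\xi+O(\rho^2)\ne0$, so $T(z)$ is smooth. We use $(T,y)$ as coordinates on each side of the stable manifold.

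\begin{lemma}\label{pass}
Fix $\rho$ small enough. For $|y|\le\rho$ and $0\le t\le T$,
\begin{gather}
|\zeta(t)|\le Ce^{-\alpha t},\qquad|(1-P)\zeta(t)|\le Cg(t)e^{-\alpha t},\qquad\Big|\frac d{dt}\big(e^{-L_0t}P\zeta(t)\big)\Big|\le Cg(t),\label{zeta}\\
C^{-1}\le e^{\lambda_uT}|\sigma(z(0))|\le C .\label{sig}
\end{gather}
The functions $z(T)$, $e^{\alpha T}\zeta(T)$ and $e^{\lambda_uT}\sigma(z(0))$ have bounded first and second derivatives with respect to $(T,y)$.
\end{lemma}
\begin{proof}
By the symmetry $\kappa'$ we have $\dot\zeta=L\zeta+G(t)\zeta$, where $\|G(t)\|_{X\to X_{-2}}\le C|z(t)-e|$. On the space containing $\zeta$, Lemma \ref{spec} gives $\|e^{Lt}\|_{X_{-2}\to X}\le C(1+t^{-1/2})e^{-\alpha t}$. On the range of $1-P$ the same holds with $25$ in place of $\alpha$. The integrals $\int_0^t(1+(t-s)^{-1/2})g(s)\,ds$ are bounded independently of $T$. So variation of constants and \eqref{g} give
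\[
\sup_te^{\alpha t}|\zeta(t)|\le C|\zeta(0)|+C\rho\sup_te^{\alpha t}|\zeta(t)| .
\]
For small $\rho$ this proves the first bound in \eqref{zeta}. Inserting it into the equations for $(1-P)\zeta$ and $P\zeta$ proves the other two.

The stable manifold is invariant, so $\sigma(z(t+s))=\big(e^{\lambda_us}+O(|z(t)-e|)\big)\sigma(z(t))$ for $1\le s\le2$. By \eqref{g} the errors are summable along the orbit. Also $|\sigma(z(T))|$ is comparable to $\rho$. This proves \eqref{sig}.

The contraction argument and these upper bounds also hold for complex $y$, and for complex $T$ with $|\im T|\le1$. One integrates along the segment $[0,T]$, on which the analytic semigroup $e^{Lt}$ obeys the same estimates up to constants. The three functions are therefore bounded and holomorphic in neighborhoods of fixed size. Cauchy's estimates finish the proof.
\end{proof}

\subsection{Contraction, oscillation and expansion}

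Choose the origin of time so that $p=\gamma(0)$ is much closer to $e$ than $\rho$. Choose $t_1>0$ so that $\xi(\gamma_1(-t_1))=\rho$. For $z$ near $e$ with $\pm\sigma(z)>0$ small, define
\[
\Pi z=\nn\,\varphi_{t_1}\tau_{\mp\pi/2}\,z(T),\qquad E(z)=e^{\alpha T(z)}\sigma(\Pi z).
\]
Then $\Pi\kappa=\kappa\Pi$, and $\Pi z\to p$ as $\sigma(z)\to0$. If a solution arrives at $z$ along $\gamma_j$, it leaves along $\gamma_{j+\sgn\sigma(z)}$.

The smooth map $\nn\varphi_{t_1}\tau_{\mp\pi/2}$ intertwines $\kappa'$ with $\kappa$. So Lemma \ref{pass} gives
\begin{equation}\label{asym}
|\Pi z-\kappa\Pi z|\le Ce^{-\alpha T(z)} .
\end{equation}
For the same reason, $\sigma(\Pi z)$ is a smooth function of $z(T)$ which vanishes when $\zeta(T)=0$. Hence $E$ is bounded, together with its first and second derivatives in $(T,y)$. By \eqref{sig},
\begin{equation}\label{rec}
\lambda_uT(\Pi z)=\alpha T(z)+\log\frac1{|E(z)|}+O(1).
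\end{equation}
Since $\alpha/\lambda_u>3/2$, for small $|\sigma(z)|$ we get
\begin{equation}\label{grow}
T(\Pi z)\ge\tfrac32T(z),\qquad|\sigma(\Pi z)|\le\tfrac12|\sigma(z)| .
\end{equation}
Thus $p$ has arbitrarily small neighborhoods
\[
\U=\{z\in\N:\ |z-p|<r,\ |\sigma(z)|<r'\}
\]
such that $\Pi$ maps $\U\setminus\{\sigma=0\}$ into $\U$.

\begin{lemma}[\textbf{Oscillation}]\label{osc}
There are constants $b_0>0$ and $\psi_0$ such that, as $(\mu,z)\to(\mu_0,p)$,
\[
E(z)=\sgn\sigma(z)\;b_0\cos\big(\beta T(z)+\psi_0\big)+o(1).
\]
\end{lemma}
\begin{proof}
By the symmetry $\kappa$ we may assume $\sigma(z)>0$.

\emph{The incoming orbit.} Along $\gamma$ the component $\zeta$ is the odd part $v$, and \eqref{zeta} holds with $g(t)=e^{-\nu t}$. So $c_0=\lim_{t\to\infty}e^{-L_0t}Pv(t)$ exists. We claim that $c_0\ne0$.

Otherwise we can solve the equation for $Pv$ from $t=\infty$, and the equation for $(1-P)v$ from $t=0$. Each such step improves the decay rate of $v$ by a fixed amount, until it exceeds $25$. But by Lemma \ref{cone} the function $e^{50t}\Q_3(v(t))$ increases, and it tends to $0$ as $t\to-\infty$. So it cannot tend to $0$ as $t\to+\infty$. This proves the claim.

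\emph{The limit.} Take a sequence $(\mu_n,z_n)\to(\mu_0,p)$ and put $T_n=T(z_n)$. By \eqref{zeta} and continuous dependence on bounded time intervals, $e^{-L_0T_n/2}P\zeta_n(T_n/2)\to c_0$. On $Z$ we have $e^{(L_0+\alpha)T}=\cos\beta T+I\sin\beta T$, where $I^2=-1$. Pass to a subsequence along which $\beta T_n\to\psi$ modulo $2\pi$, and put $c=(\cos\psi+I\sin\psi)c_0$. By \eqref{zeta}, for fixed $t\le0$,
\[
\big|e^{\alpha T_n}\zeta_n(T_n+t)-e^{L_0t}c\big|\le Ce^{(\nu-\alpha)t}+o(1).
\]
By parabolic smoothing, a subsequence of $e^{\alpha T_n}\zeta_n(T_n+\cdot)$ converges locally uniformly. Its limit $f_c$ solves \eqref{red} linearized along $\gamma_1(t-t_1)$, and
\[
f_c(t)=e^{L_0t}c+o(e^{-\alpha t})\quad\text{as }t\to-\infty .
\]
There is only one such solution. Indeed, by the first estimate in the proof of Lemma \ref{pass}, a difference $f$ of two of them satisfies $|f(s)|\le Ce^{-\alpha(s-t)}|f(t)|$ for $t\le s\le0$, and we let $t\to-\infty$.

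Every $\psi$ occurs for some sequence. Hence $f_c$ exists for all $c\in Z$ and is linear in $c$. Therefore $E(z_n)\to\ell(c)$, where $\ell(c)$ is the derivative of $\sigma\circ\nn\varphi_{t_1}\tau_{-\pi/2}$ at $\gamma_1(-t_1)$ in the direction $f_c(0)$. It remains to show that the linear functional $\ell$ is not zero.

\emph{The outgoing orbit.} Adding $\vartheta\,\partial\gamma_1$ to $f_c$, where $\dot\vartheta$ is the derivative of the drift in \eqref{red} in the direction $f_c$, gives a solution of the linearization of \eqref{ladder}. Apply $\tau_{-\pi/2}$ to these solutions and add the solution $\partial\gamma$. We obtain a three-dimensional space $\mathcal S$ of solutions of \eqref{lin} along $\gamma$, with $\epsilon=-1$. All of them are $O(e^{-\alpha t})$ as $t\to-\infty$.

By Lemma \ref{cone}, $e^{50t}\Q_3(b(t))$ is positive and increasing for nonzero $b\in\mathcal S$. So no such $b$ is $o(e^{-25t})$ as $t\to+\infty$. By Lemma \ref{spec} and persistence of dichotomies, the solutions on $[t_0,\infty)$ which are $o(e^{-25t})$ have codimension three, if $t_0$ is large. Hence $\mathcal S$ is a complement of them.

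Suppose that $\ell=0$. Then every element of $\mathcal S$ is tangent to the stable manifold modulo $\partial\gamma$, and so it is bounded for $t\ge0$. It follows that every solution on $[t_0,\infty)$ is bounded. This contradicts persistence of dichotomies with $\eta=-\lambda_u/2$.
\end{proof}

The second derivatives of $E$ are bounded, so the error in Lemma \ref{osc} also has a small derivative in $T$. We shrink $J$ and $\U$ so that on $\U$ the error is at most $b_0/10$, and its derivative in $T$ is at most $b_0\beta/10$.

\begin{lemma}[\textbf{Expansion}]\label{exp}
There are $\Lambda,E_*>0$ with the following property. Let $z\in\U$ with $\sigma(z)\ne0$ and $0<|E(z)|\le E_*$. Let $h$ belong to the cone $|DT(z)h|\ge\Lambda|h|$. Then $h'=D\Pi(z)h$ belongs to the cone at $\Pi z$, and $|DT(\Pi z)h'|\ge2|DT(z)h|$. The cone has nonempty interior if $|\sigma(z)|$ is small.
\end{lemma}
\begin{proof}
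Write $\delta T=DT(z)h$ and $\delta T'=DT(\Pi z)h'$. By Lemma \ref{pass},
\[
|h'|\le C(|\delta T|+|h|),\qquad\frac{|D\sigma(z)h|}{|\sigma(z)|}\le C(|\delta T|+|h|).
\]
Taking the unstable eigenvector as $h$ in the second bound proves the last claim.

If $|E|\le b_0/10$, then the cosine in Lemma \ref{osc} is at most $1/5$ in absolute value, so $|\partial_TE|\ge b_0\beta/2$. For large $\Lambda$ this gives $|DE(z)h|\ge b_0\beta|\delta T|/4$ in the cone. Now differentiate $\log|E|=\alpha T+\log|\sigma\circ\Pi|$ and use the second bound at $\Pi z$:
\[
\frac{b_0\beta|\delta T|}{4|E|}\le\alpha|\delta T|+C(|\delta T'|+|h'|).
\]
Since $|h'|\le C|\delta T|$, both conclusions hold when $E_*$ is small.
\end{proof}

\section{Proofs of the main theorems}\label{s6}

\subsection{Stability and time averages}

\begin{proof}[Proof of Theorem \ref{A}]
Part (i) is Theorem \ref{conn}.

(ii) A solution starting close to $\Sigma$ stays close to $\Sigma$ until it enters a translate of $\U$, unless it converges to a translate of $e$. From then on it is described by the iterates $z_n=\Pi^nz$. If some $\sigma(z_n)$ vanishes, the solution converges to a translate of $e$. Otherwise $T_n=T(z_n)\to\infty$ by \eqref{grow}, and $z_n\to p$.

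Between $z_n$ and $z_{n+1}$ the solution is close, up to translation, first to $\gamma$ and then to $\gamma_{\pm1}$. By \eqref{g} and continuous dependence, the error tends to $0$ as $z_n\to p$. Since $\U$ can be taken arbitrarily small, $\Sigma$ is asymptotically stable.

The drift $c(z)$ is odd under $\kappa$ and $\kappa'$. So during the $n$-th passage
\[
|\dot\theta|\le C\min\big(e^{Ct}|z_n-\kappa z_n|,\ e^{-\alpha t}\big).
\]
The total drift during this passage is at most $C|z_n-\kappa z_n|^{\eta}$ for some $\eta>0$. The angle used by $\nn$ is $O(e^{-\alpha T_n})$. By \eqref{asym} and \eqref{grow} these angles are summable, and their sum is small if $z_0$ is close to $p$. Hence the solution approaches one translate of $\Gamma$.

(iii) Let $z\in\B$ be a point whose solution converges to a fixed point. Then for some integer $n$ and a suitable fixed angle $\theta$, the function $\sigma\circ\nn\tau_\theta\varphi_n$ vanishes at $z$. Its derivative is nonzero, because $D\varphi_n$ has dense range. So such points lie in a countable union of $C^1$ hypersurfaces.

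Every other solution in $\B$ makes infinitely many passages. During the $n$-th one, its second mode is close to $(-1)^nw$ for a fixed $w\ne0$, except for a bounded time. At the end of this passage the time average of the second mode is
\[
(-1)^nw\,\frac{T_n-T_{n-1}+T_{n-2}-\cdots}{T_n+T_{n-1}+T_{n-2}+\cdots}+o(1).
\]
By \eqref{grow} the fraction is at least $1/9$. So the average has no limit.
\end{proof}

\subsection{Switching}

\begin{lemma}\label{all}
Let a continuous curve in $\U$ contain points where $\sigma$ is positive and points where it is negative. Then for every $s\in\{\pm1\}^{\mathbb N}$ it contains a point $z$ with $\sgn\sigma(\Pi^{n-1}z)=s_n$ for all $n\ge1$.
\end{lemma}
\begin{proof}
We construct nested compact arcs. On the $n$-th arc, $\Pi^n$ is continuous, the first $n$ signs are as prescribed, and $\sigma\circ\Pi^n$ takes both signs. For $n=0$ this is the assumption.

Given the $n$-th arc, choose a half-open subarc on which $\sigma\circ\Pi^n$ has the sign $s_{n+1}$ and tends to $0$ at the open end. There $T\circ\Pi^n$ is continuous and unbounded. By Lemma \ref{osc}, $\sigma\circ\Pi^{n+1}$ takes both signs on some compact part of this subarc. This is the next arc. Any point common to all the arcs has the required property.
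\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Lemma \ref{all} to a short segment through $p$ in the direction of the unstable eigenvector. If $\U$ is small enough, the proof of Theorem \ref{A}(ii) shows that the resulting solution $\varepsilon$-follows $s$.
\end{proof}

\subsection{Switching in every open subset of the basin}

The cosine in Lemma \ref{osc} makes \eqref{rec} a map with critical points. These might trap an open set of solutions with a common sequence of signs. We show that this cannot persist on an interval of parameters. Below, $\nn$ may include a fixed translation.

\begin{lemma}\label{dense}
Let $I\subset J$ be an interval, let $U\subset X$ be a ball, and let $t_*>0$. Assume that $z(\mu,u)=\nn\varphi_{t_*}(u)\in\U$ for all $(\mu,u)\in I\times U$. Then $\sigma(\Pi^nz(\mu,u))=0$ for some $n$ and some $(\mu,u)\in I\times U$.
\end{lemma}
\begin{proof}
Suppose not. Then $T_n=T(\Pi^nz)$ and $E_n=E(\Pi^nz)$ are continuous on the connected set $I\times U$, and $E_n\ne0$. By Lemma \ref{osc}, the function $\theta_n=\beta T_n$ varies by at most $2\pi$ on $I\times U$. By \eqref{rec},
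\[
\theta_{n+1}=\delta(\mu)\theta_n+\frac\beta{\lambda_u}\log\frac1{|E_n|}+O(1),\qquad\delta=\frac\alpha{\lambda_u}.
\]
By Lemma \ref{ratio} there are $\mu_1,\mu_2\in I$ with $\delta(\mu_1)>\delta(\mu_2)$. Since $E$ is bounded, $\theta_{n+1}\ge\delta(\mu_1)\theta_n-C$ at $\mu_1$. The same then holds on all of $I\times U$, with a larger $C$. So at $\mu_2$,
\[
\frac\beta{\lambda_u}\log\frac1{|E_n|}\ge\big(\delta(\mu_1)-\delta(\mu_2)\big)\theta_n-C\to\infty,
\]
uniformly on $U$.

Fix $\mu=\mu_2$. After increasing $t_*$ and shrinking $U$, we may assume that $|E_n|\le E_*$ for all $n\ge0$, and that the cone of Lemma \ref{exp} has nonempty interior at $z(\mu_2,u)$. The derivative of $u\mapsto z(\mu_2,u)$ has dense range in the tangent space of $\N$. So $U$ contains a segment whose image is tangent to the interior of the cone. By Lemma \ref{exp}, each $T_n$ is monotone along this segment, and its variation at least doubles with each step. This contradicts the bound on the variation of $\theta_n$.
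\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Fix a countable base of balls $U\subset X$. Let $O_U$ be the set of $\mu\in J$ for which some solution starting in $U$ converges to a translate of $e$. Near such a solution's initial point, a function $\sigma\circ\nn\varphi_t$ vanishes and takes both signs, as in the proof of Theorem \ref{A}(iii). This persists when $\mu$ changes, so $O_U$ is open.

Suppose that $U$ meets $\B$ for some $\mu$. Then $U$ contains a point whose solution makes infinitely many passages, and so enters a translate of $\U$. The same holds for nearby points and parameters. By Lemma \ref{dense}, $\mu$ lies in the closure of $O_U$.

The boundary of $O_U$ is nowhere dense. So the parameters lying in none of these boundaries form a residual subset of $J$. For each of them, the points whose solutions converge to a translate of $e$ are dense in $\B$.

Fix such a $\mu$, an open set $U\subset\B$, and $\varepsilon>0$. Take $\U$ as small as in the proof of Theorem \ref{B}. Some open subset of $U$ flows into a translate of $\U$. It contains a point whose solution converges to a fixed point, and this solution meets a translate of $\U\cap\{\sigma=0\}$ at some time $t_0$. Since $D\varphi_{t_0}$ has dense range, $U$ contains a segment which $\nn\varphi_{t_0}$ maps to a curve as in Lemma \ref{all}. This proves the first claim.

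In particular $U$ contains two solutions which are close at time $t_0$, of which one then stays near a translate of $e$ and the other leaves along a connection. They separate by a distance independent of $U$. This is sensitive dependence.

Finally, finitely many consecutive signs of a solution do not change under small perturbations of its initial point. So, for each finite word, the initial data whose signs contain this word include an open dense subset of $\B$. Intersecting over all words gives the last claim.
\end{proof}

\appendix
\section{The ratio of the eigenvalues}\label{app}

\begin{lemma}\label{ratio}
The function $\delta=\alpha/\lambda_u$ is not constant on any subinterval of $J$.
\end{lemma}
\begin{proof}
We continue $e^\pm$ analytically to their bifurcation from the origin. Put $w_j=s^jW_j$ with $W_1=1$. The equations for a fixed point become
\[
\mu=\frac14+\frac14\sum_is^{2i}W_iW_{i+1},\qquad
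W_j=\frac{2\sum_is^{2i}W_iW_{i+j}-\sum_{i<j}W_iW_{j-i}}{8\mu j^3-2j}\quad(j\ge2).
\]
Let $s$ be complex with $|s|^2<1.4$. Consider the complex domain given by $|\mu-\frac14|<0.04$ and $\sup_{j\ge2}10^j|W_j|<11$. The right sides define a holomorphic map of this domain into the set
\[
|\mu-\tfrac14|\le0.0392,\qquad\sup_{j\ge2}10^j|W_j|\le10.96 .
\]
Indeed, the denominator is at least $1.68j^3-2j$ in absolute value. The numerator is at most $103.44\cdot10^{-2}$ for $j=2$, and at most $(121(j-1)+3.44)10^{-j}$ for $j\ge3$.

By the Earle--Hamilton theorem \cite{EH}, a holomorphic map of a bounded domain into a subset at positive distance from its boundary has a unique fixed point, to which all iterates converge. This fixed point is holomorphic in $s$ and real for real $s$. By uniqueness, the resulting branch contains the fixed points of Lemma \ref{fixed} for $\mu\in J$, with $s=w_1$.

For $0\le s<\sqrt{1.4}$ we have $0.21\le\mu\le0.29$, $|w_2|\le0.16$ and $|e^\pm|_6\le0.02$. The estimates of Lemmas \ref{leave} and \ref{cone} in the real odd sector then hold with more room. At $e^+$, the relevant form in Lemma \ref{leave} is at least $(0.7+2s)b_1^2+4sb_1b_3+2.6b_3^2$, which is positive definite. At $e^-$, in Lemma \ref{cone} we have $l_1\ge9.3$, $l_3\ge3.4$, $h_5'\ge16$ and $\Phi<0.2$.

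By Lemma \ref{inertia}, the real odd sector has exactly one unstable eigenvalue $\lambda_u$ at $e^+$. It has exactly two eigenvalues with real part above $-25$ at $e^-$; we denote their sum by $-2\alpha$. Thus $\delta$ extends to a real analytic function of $s\in[0,\sqrt{1.4})$.

At $s=0$ we have $\mu=\frac14$, $\lambda_u=\lambda_1=\frac34$ and $\alpha=-\frac12(\lambda_1+\lambda_3)=\frac{21}4$. So $\delta=7$ there. On $J$ we have $\delta<7$ by Lemma \ref{spec}. Hence $\delta$ is a nonconstant analytic function of $s$, and the claim follows.
\end{proof}

\end{document}
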